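\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\wt}{wt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}
\newenvironment{remark}{\begin{rem}\normalfont}{\end{rem}}

\title[KPZ growth in high dimension]{Brownian geodesics and exponential gaps\\ in high dimensional KPZ growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy\maketitle

\begin{abstract}
The large time limit of growth models in the Kardar-Parisi-Zhang (KPZ) class is known explicitly in one spatial dimension. For higher dimension $d$, physicists have a mean-field solution with one step of replica symmetry breaking. It is derived by sending $d$ to infinity before time, whereas KPZ scaling requires that time go to infinity first.

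We identify explicit limit laws in the KPZ order of limits, for last passage percolation through Poisson points with arbitrary bounded weights. As first time and then $d$ tend to infinity, the coordinates of the geodesic become independent Brownian motions at all but a vanishing fraction of the scales. The energy gap to the best distant path becomes an independent exponential variable, whose mean is exactly the diffusivity of these Brownian motions. The convergence holds under the law biased by the squared diffusivity.

The proof uses no exact formulas. It rests on the invariance of the model under shears which move the geodesic and leave its competitors fixed.
\end{abstract}

\section{Introduction}

The equation of Kardar, Parisi and Zhang (KPZ)~\cite{KPZ},
\begin{equation*}
\partial_t h=\tfrac12\Delta h+\tfrac12|\nabla h|^2+\eta,\qquad x\in\R^d,
\end{equation*}
describes an interface driven by a local noise $\eta$. At strong noise its large scale behavior should be that of last passage percolation (LPP), where the height is the maximal energy of a directed path. The central problem is to find the universal limit, for large time, of the energies and of the maximizing paths, called geodesics.

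For $d=1$ the limits are the KPZ fixed point~\cite{MQR} and the directed landscape~\cite{DOV}. Convergence for some non-solvable planar models has recently been announced; see the account in~\cite{KSZ}. For $d\geq2$ the rigorous results are bounds and relations, and they do not identify a limit law. Corwin, Ferrari and P\'ech\'e~\cite{CFP} proved slow decorrelation in any dimension, assuming that one-point limits exist. Chatterjee~\cite{Cha} proved the scaling relation between the exponents, assuming that these exist. A power improvement over the linear variance bound for isotropic first passage percolation was obtained only this year~\cite{BSS,AB}.

Physics offers one explicit picture beyond $d=1$. It comes from the solution of Derrida and Spohn~\cite{DS} on trees, the $1/d$ expansion of Cook and Derrida~\cite{CD}, and the replica theory of M\'ezard and Parisi~\cite{MP}, which was applied to Burgers turbulence in~\cite{BMP}. In this picture replica symmetry is broken in one step. The geodesic is Brownian, a nearly optimal path is either very close to it or very far from it, and the energy gap to the best far path is exponential. For rigorous work on the free energy in this limit see~\cite{BK}.

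These computations take $d\to\infty$ first, which removes the main feature of a finite dimension. In $\R^d$ a path can reach only polynomially many places in a given time, so different paths meet again at every scale. The effect accumulates over infinitely many scales as time grows. How much of the mean-field picture survives is at the heart of the debate about an upper critical dimension; see~\cite{LGO}.

In this paper we let time go to infinity first, and we prove that the three features above are recovered as $d$ grows (Theorem~\ref{main}). We also obtain an exact relation between amplitudes: the mean of the gap equals the diffusivity of the geodesic. The limit does not depend on the law of the weights. The theorem concerns most scales and a size-biased law; Remark~\ref{scope} describes its scope.

The proof has three steps. First, in high dimension the fluctuations grow at most like a small power of time. Second, the cost of moving away from the geodesic is monotone in the distance and grows slowly, so it is nearly constant over long ranges of distances. This is the principle of~\cite{CFP}, that ordered quantities with the same limit must agree, used across scales. Third, we shear only the slab of space which contains the geodesic. This preserves the law of the environment and yields a transport equation for the gap and the shape of the geodesic, which we solve.

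Several ingredients are borrowed. Shear invariance is the statistical tilt symmetry of~\cite{SVBO}, used for Poisson models in~\cite{BCK}. Bounding fluctuations by comparing disjoint paths is an idea familiar from~\cite{Cha}. That invariance of a system of competing energies forces exponential laws is the theme of~\cite{RA}.

\subsection*{Outline}
Section~\ref{sec_result} defines the model and states the theorem. Section~\ref{sec_conc} proves the concentration estimate which we need as input. Section~\ref{sec_proof} identifies the limit.

\section{A limit theorem for geodesics and gaps}\label{sec_result}

Let $d\geq3$ and let $\nu$ be a finite nonzero measure on $\R$ with bounded support. Let $\Pi_1,\Pi_2,\ldots$ be independent Poisson processes of points $z\in\R^d$ with weights $w(z)$, of intensity $dz\,\nu(dw)$. A \emph{path} is a sequence $\gamma(0),\ldots,\gamma(n+1)$ with $\gamma(k)\in\Pi_k$ for $1\leq k\leq n$. We write
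\[
\nabla\gamma(k)=\gamma(k)-\gamma(k-1),\quad
\langle\gamma,\varphi\rangle=\sum_{k=1}^{n+1}\nabla\gamma(k)\cdot\nabla\varphi(k),\quad
\|\gamma\|^2=\langle\gamma,\gamma\rangle .
\]
If $\psi$ is scalar, $\langle\gamma,\psi\rangle$ is a vector of $\R^d$. Superscripts denote coordinates. The energy of a path is
\[
S(\gamma)=\sum_{k=1}^n w(\gamma(k))-\tfrac12\|\gamma\|^2 .
\]
Maximizing $S$ solves the inviscid KPZ equation with kicks at the Poisson points. The case of constant weights appears in~\cite{CFNY}.

Consider the paths with $\gamma(0)=\gamma(n+1)=0$. Almost surely their energies are distinct, and only finitely many exceed any given level. Let $X$ be the maximizer, interpolated linearly, and put $\gap(\gamma)=S(X)-S(\gamma)$. The cost of being at distance $r$ from the geodesic at time $t$, in a fixed direction, is
\[
G(t,r)=\min\{\gap(\gamma):|\gamma^1(t)-X^1(t)|>r\}.
\]

We observe $X$ at a scale $\tau\in\{1,2,4,\ldots\}$, $\tau\leq n/4$, around an independent time $t$ which is uniform on the integers of $[n/4,3n/4]$. The symbols $\bP,\bE$ include the average over $t$, while $\PP,\E$ refer to the environment only. The \emph{diffusivity} at scale $\tau$, and the law biased by its square, are
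\[
D=\frac{|X(t+\tau)-X(t)|^2}{d\,\tau},\qquad d\widehat\bP=\frac{D^2}{\bE D^2}\,d\bP .
\]

\begin{theorem}\label{main}
Fix $m\geq1$, $b>0$ and $\e>0$. There is a $d_0$ with the following property. For every $d\geq d_0$, every $\nu$, and all $n$ large enough (depending also on $d$ and $\nu$), statements {\rm(a)} and {\rm(b)} hold for all but at most $\e\log_2 n$ of the scales $\tau$.

{\rm(a)} The geodesic is close to a Wiener helix:
\[
\bE\sup_{s,s'\in[0,1]}\Big(\frac{|X(t+s\tau)-X(t+s'\tau)|^2}{d\,\tau}-D|s-s'|\Big)^2\leq\e\,\bE D^2 .
\]

{\rm(b)} Under $\widehat\bP$, the law of
\[
\bigg(\Big(\frac{X^i(t+s\tau)-X^i(t)}{\sqrt{\tau D}}\Big)_{i\leq m,\ s\in[0,1]},\
\frac{G(t,\sqrt{\tau D})}{D},\ \frac{G(t,b\sqrt{\tau D})}{D}\bigg)
\]
is within L\'evy-Prokhorov distance $\e$ of the law of $(W,\mathcal E,\mathcal E)$ on $C([0,1],\R^m)\times\R^2$. Here $W$ is a standard Brownian motion in $\R^m$ and $\mathcal E$ is an independent exponential variable of mean one.
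\end{theorem}

The same variable $\mathcal E$ appears for every $b$. Thus moving away from the geodesic by a tiny fraction of its natural scale costs as much as moving away by a huge multiple of it. This is the one-step structure. No such statement is expected for $d=1$, where geodesics of the directed landscape have H\"older exponent $2/3$~\cite{DOV}.

\begin{remark}\label{scope}
Both parts weight configurations by the fourth power of the displacement. If $D/(\bE D^2)^{1/2}\to1$ in probability, as one expects, then $\widehat\bP$ and $\bP$ merge in total variation. We do not prove this concentration. Nor do we determine the one-point law of the height, or decide whether the limit is already exact in some finite dimension.
\end{remark}

The following symmetry is used throughout. A \emph{mode} is a function on $\{0,\ldots,n+1\}$ vanishing at both ends. For an $\R^d$-valued mode $\varphi$, the \emph{shear} $T_\varphi$ translates each $\Pi_k$ by $-\varphi(k)$. It preserves $\PP$, and it turns a path $\gamma$ into the path $\gamma-\varphi$, of energy
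\begin{equation}\label{shear}
S(\gamma)+\langle\gamma,\varphi\rangle-\tfrac12\|\varphi\|^2 .
\end{equation}
Hence $X_\varphi:=X\circ T_\varphi+\varphi$ is a path in the original environment, and it maximizes $S+\langle\cdot,\varphi\rangle$. In particular
\begin{equation}\label{tilt}
\gap(X_\varphi)\leq\langle X_\varphi-X,\varphi\rangle,\qquad
\langle\gamma,\varphi\rangle\leq\gap(\gamma)+\langle X_\varphi,\varphi\rangle\quad\text{for all }\gamma .
\end{equation}
For integers $s<s'$, let $\psi_{s,s'}$ be the scalar mode with
\[
\nabla\psi_{s,s'}=(s'-s)^{-1/2}\Big(\one_{(s,s']}-\frac{s'-s}{n+1}\Big).
\]
Then $\|\psi_{s,s'}\|\leq1$ and $\langle\gamma,\psi_{s,s'}\rangle=(\gamma^\circ(s')-\gamma^\circ(s))/\sqrt{s'-s}$, where $\gamma^\circ$ is $\gamma$ minus the affine function with the same endpoints.

\section{Concentration for arbitrary boundary conditions}\label{sec_conc}

In this section $C$ denotes absolute constants. A \emph{boundary condition} is a finite set of triples $(x,y,c)\in\R^d\times\R^d\times\R$. Each triple allows the paths from $x$ to $y$ and adds $c$ to their energy. We write $\Phi$ for the maximal energy and $X$ for a maximizer. Formulas (\ref{shear}) and (\ref{tilt}) remain valid. Set
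\[
\Psi_n(\lambda)=\sup\log\E e^{\lambda(\Phi-\E\Phi)},\qquad
g_n=\inf\{g>0:\Psi_n(\pm1/g)\leq1\},
\]
with the supremum over all boundary conditions. By Fatou's lemma, $\Psi_n$ also bounds countable boundary conditions with integrable $\Phi$.

\begin{proposition}\label{conc}
There are numbers $\e_d\to0$, not depending on $\nu$, such that $g_n\leq C_{d,\nu}\,n^{\e_d}$ for all $n$.
\end{proposition}

Conditioning on the layers outside a block of consecutive layers gives a countable boundary condition for that block. Split the layers into two blocks, integrate over the second, and apply Jensen's inequality to the conditional mean given the first. This yields
\begin{equation}\label{subadd}
\Psi_{n+n'}\leq\Psi_n+\Psi_{n'} .
\end{equation}
Since $\Psi_n$ is convex and vanishes at $0$, it follows that $g_{n+n'}\leq g_n+g_{n'}$. For $n=1$, a path through $z$ has energy
\[
c-\tfrac14|x-y|^2+w(z)-\big|z-\tfrac{x+y}2\big|^2 .
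\]
So $\Phi$ differs from a constant by at most a bounded term plus the squared distance from a fixed point to $\Pi_1$. Hence every $g_n$ is finite.

Let $\PP_\lambda$ be the law with density $e^{\lambda\Phi}/\E e^{\lambda\Phi}$.

\begin{lemma}\label{modes}
If $\Psi_n(\pm2\Lambda)\leq d$ and $|\lambda|\leq\Lambda/2$, then $\E_\lambda|\langle X,\psi\rangle|^4\leq Cd^2/\Lambda^2$ for every scalar mode with $\|\psi\|\leq1$.
\end{lemma}

\begin{proof}
Assume $\E\Phi=0$ and put $\xi=\langle X,\psi\rangle$. By (\ref{shear}), $\Phi\circ T_{\theta\psi}\geq\Phi+\theta\cdot\xi-|\theta|^2/2$ for $\theta\in\R^d$. Multiply by $\Lambda$, exponentiate, and integrate over a centered Gaussian $\theta$ of covariance $\Lambda^{-1}\mathrm{Id}$. We get
\[
\E e^{\Lambda\Phi+\Lambda|\xi|^2/4}\leq2^{d/2}\,\E e^{\Lambda\Phi}\leq2^{d/2}e^d .
\]
As $\E e^{\lambda\Phi}\geq1$ and $\E e^{(2\lambda-\Lambda)\Phi}\leq e^d$, the Cauchy-Schwarz inequality gives $\E_\lambda e^{\Lambda|\xi|^2/8}\leq e^{2d}$. The claim follows.
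\end{proof}

\begin{proof}[Proof of Proposition~\ref{conc}]
Let $N\geq4$, $\bar d\in(d/2,d]$ and $n\geq\max(N,\bar d)$ be powers of two. We show that
\begin{equation}\label{rec}
g_n\leq C\ell,\qquad \ell:=\max\big(4g_{n/N}\log N,\ 2N^7g_{n/\bar d}\big).
\end{equation}
This suffices. Given $\alpha>0$, choose $N$ with $4C\log N\leq N^\alpha$. Once $2CN^7\leq\bar d^{\,\alpha}$, induction gives $g_n\leq C_{d,\nu}n^\alpha$ for powers of two, and subadditivity extends this to all $n$.

Fix a boundary condition and $|\lambda|\leq1/\ell$, and let $Z=e^{\lambda\Phi}$. Cut the layers into $N$ equal blocks. Among pairs of paths sharing no Poisson point in block $j$, let $\Phi_j$ be the supremum of the smaller of the two energies. Put $\delta_j=\min(1,(\Phi-\Phi_j)/\ell)$.

\emph{Step 1: disjoint paths bound the entropy.}
The subscript $j$ on $\PP,\E,\Var,\Ent$ means that only block $j$ is integrated. The BK inequality for marked Poisson processes~\cite{vdB} bounds the probability that two increasing events occur disjointly by the product of their probabilities. Applied in bounded regions which exhaust space, it gives $\PP_j(\Phi_j>u)\leq\PP_j(\Phi>u)^2$. Equivalently,
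\[
\PP_j(\Phi>u)\,\PP_j(\Phi\leq u)\leq\PP_j(\Phi_j\leq u<\Phi).
\]
Let $a=\E_j\Phi$, and let $\bar\Phi$ be $\Phi$ truncated to $[a-\ell,a+\ell]$. Then
\[
\Var_j\bar\Phi\leq2\ell\int_{a-\ell}^{a+\ell}\PP_j(\Phi>u)\,\PP_j(\Phi\leq u)\,du\leq4\ell^2\,\E_j\delta_j .
\]
We have $\E_je^{|\Phi-a|/g_{n/N}}\leq2e$ and $\ell\geq4g_{n/N}\log N$. Therefore
\[
\PP_j(\Phi\neq\bar\Phi)\leq C/N,\qquad \E_j(Z-e^{\lambda\bar\Phi})^2\leq C\lambda^2\ell^2e^{2\lambda a}/N .
\]
Moreover $\E_jZ\geq e^{\lambda a}$, and $Z\geq e^{\lambda a-1}$ when $\Phi=\bar\Phi$. Hence
\[
\Ent_jZ\leq\frac{\Var_jZ}{\E_jZ}\leq C\lambda^2\ell^2\,\E_j\big[Z(\delta_j+1/N)\big].
\]
The tensorization inequality $\Ent Z\leq\sum_j\E\Ent_jZ$, see~\cite{BLM}, now gives
\begin{equation}\label{ent}
\frac{\Ent Z}{\E Z}\leq C\lambda^2\ell^2\Big(1+\sum_{j=1}^N\E_\lambda\delta_j\Big).
\end{equation}

\emph{Step 2: a direction in which the geodesic is straight.}
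Let $\Lambda=N^7/\ell$. By (\ref{subadd}), $\Psi_n(\pm2\Lambda)\leq\bar d\leq d$. The average of $(u\cdot\xi)^4$ over unit vectors $u$ is at most $3|\xi|^4/d^2$. Apply Lemma~\ref{modes} to the modes $\psi_{s,s'}$, and then Kolmogorov's continuity criterion with $u$ uniformly random. We find a deterministic unit vector $u$ such that
\[
\omega:=(n+1)^{-1/2}\max_k|u\cdot X^\circ(k)|\qquad\text{satisfies}\qquad\E_\lambda\omega\leq C\Lambda^{-1/2}.
\]

\emph{Step 3: a disjoint competitor.}
Let $\psi(k)=k(n+1-k)/(n+1)^{3/2}$, $\kappa=\sqrt{\ell/N}$ and $\varphi=\kappa u\psi$. Then $\|\psi\|\leq1$, and summation by parts gives $|u\cdot\langle X,\psi\rangle|\leq2\omega$. The derivative of $s\mapsto\Phi\circ T_{su\psi}$ is $u\cdot\langle X,\psi\rangle\circ T_{su\psi}$. Since shears preserve $\PP$,
\[
\E|Z\circ T_\varphi-Z|\leq2|\lambda|\kappa\,\E[Z\omega]\leq CN^{-4}\,\E Z .
\]
With Markov's inequality, this shows that the event $\{\max(\omega,\omega\circ T_\varphi)\leq\kappa/N^2\}$ has $\PP_\lambda$-probability at least $1-C/N$.

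On this event $\gap(X_\varphi)\leq2\kappa^2=2\ell/N$, by (\ref{tilt}). Also, $X_\varphi(k)=X(k)$ forces $|p(k/(n+1))|\leq2/N^2$ for a certain monic quadratic polynomial $p$. The set $\{|p|\leq2/N^2\}$ consists of at most two intervals, of total length at most $4/N$. So $X$ and $X_\varphi$ share points in at most $12$ blocks, and $\sum_j\delta_j\leq14$. Altogether $\sum_j\E_\lambda\delta_j\leq C$.

For $f(\lambda)=\log\E e^{\lambda(\Phi-\E\Phi)}$, inequality (\ref{ent}) now reads $\lambda f'-f\leq C\lambda^2\ell^2$. Integration gives $f(\lambda)\leq C\lambda^2\ell^2$ for $|\lambda|\leq1/\ell$, which proves (\ref{rec}).
\end{proof}

\section{Identification of the limit}\label{sec_proof}

We return to paths from $0$ to $0$. We may assume $2\leq m<d$.

\subsection{Choice of the scale}
We do not know the size of the gap in advance, so we integrate over all energy levels $x>0$. The \emph{weight} of a family of events $(E_x)_{x>0}$ is
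\[
\wt(E_x)=\int_0^\infty\bP(E_x)\,x\,dx .
\]
Note that $\wt(E_{cx})=c^{-2}\wt(E_x)$ and $\wt(|\xi|>\sqrt x)=\bE|\xi|^4/2$. Define
\[
\rho_i(t,x)=\max\{|\gamma^i(t)-X^i(t)|:\gap(\gamma)\leq x\},
\]
so that $G(t,r)\leq x$ if and only if $\rho_1(t,x)>r$. Set
\[
h(\sigma)=\wt\big(\rho_1(t,x)\leq\sqrt{\sigma x}\big),\qquad
a(\sigma)=\sigma^{-2}\,\bE\big(X^1(t+\sigma)-X^1(t)\big)^4,
\]
and $\Theta(\sigma)=h(\sigma)+\max_{\sigma'\leq\sigma}a(\sigma')$, where $\sigma'$ runs over the powers of two. Both terms of $\Theta$ are nondecreasing.

\begin{lemma}\label{apriori}
For $1\leq\sigma\leq n/300$ and large $n$, we have $c_{d,\nu}\leq\Theta(\sigma)\leq C_{d,\nu}n^{2\e_d}$ with $c_{d,\nu}>0$. The upper bound also holds with $t$ fixed anywhere in $[n/8,7n/8]$.
\end{lemma}

\begin{proof}
Lemma~\ref{modes} with $\lambda=0$ and Proposition~\ref{conc} give $\E|\langle X,\psi\rangle|^4\leq C_{d,\nu}n^{2\e_d}$ whenever $\|\psi\|\leq1$. This bounds $a$.

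To bound $h$, let $\psi\geq0$ be the mode of norm one which is affine on each side of $t$. Then $\psi(t)\geq\sqrt n/4$ and $\langle\gamma,\psi\rangle=\gamma(t)/\psi(t)$. Put $\xi=\langle X^1,\psi\rangle$ and $\varphi=\frac12\sqrt x\,e_1\psi$. If $|\xi|$ and $|\xi\circ T_\varphi|$ are at most $\sqrt x/8$, then $\gap(X_\varphi)\leq x$ by (\ref{tilt}), and $X^1_\varphi(t)-X^1(t)\geq\sqrt{nx}/16>\sqrt{\sigma x}$. Hence $h(\sigma)\leq2\wt(|\xi|>\sqrt x/8)\leq C_{d,\nu}n^{2\e_d}$.

For the lower bound, count the sequences of Poisson points in the layers from $\lceil n/4\rceil$ to $\lfloor3n/4\rfloor+1$ which start within distance $n^2$ of the origin and have $\sum|\nabla\gamma|^2\leq\delta n$. By the formula for the volume of a ball, their expected number is at most $n^{2d}(C_{d,\nu}\delta^{d/2})^{n/3}$ for small $\delta$. This tends to zero. By the moment bound above, $|X(\lceil n/4\rceil)|\leq n^2$ with probability tending to one. So $\bE|X(t+1)-X(t)|^2\geq\delta/2$, and isotropy gives $a(1)\geq(\delta/2d)^2$.
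\end{proof}

Suppose that Theorem~\ref{main} fails for some $m,b,\e$. Then along a sequence $d\to\infty$ there are measures $\nu$ and arbitrarily large $n$ with more than $\e\log_2n$ bad scales. Choose powers of two $K=K(d)\to\infty$ with $\e_dK\log K\to0$. Sum $\log(\Theta(K\tau)/\Theta(\tau/K))$ over the scales $K^2\leq\tau\leq n^{1-\e/2}$. The sum telescopes, so by Lemma~\ref{apriori} the inequality
\begin{equation}\label{flat}
\Theta(K\tau)\leq(1+1/K)\,\Theta(\tau/K)
\end{equation}
fails for at most $CK\log K\,(\e_d\log n+C_{d,\nu})$ of these scales. Thus, for large $d$ and then large $n$, some bad scale in this range satisfies (\ref{flat}). We fix such a sequence $(d,\nu,n,\tau)$. We shall show that along a subsequence the errors in (a) and (b) tend to zero, which is a contradiction.

From now on limits are taken along this sequence, and constants are uniform along it. Write $\Theta=\Theta(\tau)$. By (\ref{flat}),
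\begin{equation}\label{flat2}
h(K\tau)-h(\tau/K)=o(\Theta),\qquad\max_{\sigma\leq K\tau}a(\sigma)\leq(1+o(1))\Theta .
\end{equation}
By Lemma~\ref{apriori}, shifting $t$ by at most $K\tau$ changes $h$ and $a$ by at most $C_{d,\nu}Kn^{2\e_d-\e/2}$. We take $n$ so large, given $d$ and $\nu$, that this is $o(\Theta)$. We call a family of events \emph{negligible} if its weight is $o(\Theta)$.

\subsection{Nearly optimal paths}
Fix a power of two $M\geq2$ and let $I=[t-M\tau,t+M\tau]$. Fix a finite set of dyadic rationals $s\in[-M,M]$ containing $0$, and call the times $t+s\tau$ \emph{nodes}. Call the coordinates $1,\ldots,m$ and $d$ \emph{marked}. Constants may depend on these choices.

Let $B(x,R)$ be the event that some path with $\gap(\gamma)\leq x$ has $|\gamma^i(k)-\gamma^i(t)|>R\sqrt{\tau x}$, for some $k\in I$ and some marked $i$.

\begin{lemma}\label{regular}
For $R$ larger than a constant, $\wt(B(x,R))\leq CR^{-4}\Theta$.
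\end{lemma}

\begin{proof}
Let $J=(s,s']$ be a dyadic subinterval of $I$, of length $M\tau2^{-l}$. Put $\xi_J(\gamma)=\langle\gamma^i,\psi_{s,s'}\rangle$, and let $T_\pm$ be the shears by $\pm\sqrt x\,e_i\psi_{s,s'}$. By the second inequality of (\ref{tilt}), every path with gap at most $x$ satisfies
\[
|\xi_J(\gamma)|\leq2\sqrt x+\max_\pm|\xi_J(X\circ T_\pm)| .
\]
Suppose that the last maximum is at most $cR2^{3l/8}\sqrt x$ for all $J$ and all marked $i$. Dyadic chaining then bounds $|\gamma^i(k)-\gamma^i(t)|$ by
\[
\sqrt{M\tau x}\,\sum_{l\geq0}2^{-l/2}(2+cR2^{3l/8})\leq R\sqrt{\tau x},
\]
if $c$ is small and $R$ is large. By shear invariance and (\ref{flat2}), the supposition fails on a family of weight at most $C\sum_l2^l(cR2^{3l/8})^{-4}\Theta\leq CR^{-4}\Theta$.
\end{proof}

Call the level $x$ \emph{tight} if $\rho_i(t',x)\leq\sqrt{\tau x/K}$ for all marked $i$ and all nodes $t'$. Call it \emph{spread} if $\rho_i(t,x)>\sqrt{K\tau x}$ for all marked $i$.

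\begin{lemma}\label{dich}
Outside a negligible family, the level $x$ is tight or spread.
\end{lemma}

\begin{proof}
Put $r=\sqrt{\tau x/K}$. By (\ref{flat2}), each family $\{r<\rho_i(t',x)\leq Kr\}$ is negligible.

Next we compare two coordinates $i\neq j$. The function
\[
p(u)=\max\{|u\cdot(\gamma(t)-X(t))|:\gap(\gamma)\leq x\}
\]
is a seminorm on the plane spanned by $e_i,e_j$, and its law is rotation invariant. Suppose that its maximum $p_*$ on the unit circle exceeds $Kr$. Since $p(u)\geq|u\cdot v|$ for a vector $v$ of length $p_*$, the set $\{p\leq r\}$ has length at most $Cr/p_*$ on the circle. Since $p$ is $p_*$-Lipschitz, the set $\{p\leq Kr\}$ has length at least $(K-1)r/p_*$ whenever $\{p\leq r\}$ is nonempty. Therefore
\[
\bP\big(\rho_i(t,x)\leq r,\ \rho_j(t,x)>Kr\big)\leq\frac CK\,\bP\big(\rho_i(t,x)\leq Kr\big),
\]
and the family on the left is negligible.

So, outside a negligible family, a level which is not spread has $\rho_i(t,x)\leq r$ for all marked $i$. Outside $B(x,K^{1/8})$ this gives $\rho_i(t',x)\leq Kr$ at every node. The first observation then shows that the level is tight.
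\end{proof}

Let $G_x=G(t,\sqrt{\tau x})$. For fixed $c>0$ and large $K$,
\begin{equation}\label{Gx}
G_x>cx\ \text{ if $cx$ is tight},\qquad G_x\leq cx\ \text{ if $cx$ is spread}.
\end{equation}
The same holds for $G(t,\beta\sqrt{\tau x})$, simultaneously for all $\beta$ in a compact subset of $(0,\infty)$. Note also that $\wt(cx\text{ is not spread})\leq Cc^{-2}\Theta$.

\subsection{Shearing one slab}
Given $x$, cut $\R^d$ into slabs $\Sigma_j$, $j\in\Z$, perpendicular to $e_d$ and of width $K^{1/4}\sqrt{\tau x}$. The cuts have an independent uniform offset, which we include in $\bP$. We say that $X$ is \emph{centered} if $X(t)$ is at distance at least $K^{3/16}\sqrt{\tau x}$ from the cuts. This has probability $1-2K^{-1/16}$, independently of $t$ and of the environment. Hence, within a family of weight $O(\Theta)$ which does not involve the offset, $X$ is centered outside a negligible family.

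Define
\[
U_j=\max\{S(\gamma):\gamma(k)\in\Sigma_j\ \forall k\in I\}-\max\{S(\gamma):\gamma(k)\notin\Sigma_j\ \forall k\in I\},
\]
and let $Y_j$ attain the first maximum. At most one $U_j$ is positive. If there is one, we write $(U,Y)=(U_j,Y_j)$. Otherwise $(U,Y)=(0,X)$.

\begin{lemma}\label{slab}
Fix $c>0$. Outside a negligible family the following hold. If $cx$ is spread, then $U\leq cx$. If $X$ is centered, then $U>0$ and $Y=X$. If $X$ is centered and $cx$ is tight, then $U>cx$.
\end{lemma}

\begin{proof}
Discard $B(cx,K^{1/8})$. If $X$ does not visit $\Sigma_j$ during $I$, then $U_j\leq0$. If $cx$ is spread, some path with gap at most $cx$ is at distance more than $\sqrt{Kc\tau x}$ from $X(t)$ in coordinate $d$. During $I$ it avoids all the slabs visited by $X$, so $U\leq cx$. A centered geodesic stays in one slab during $I$. If moreover $cx$ is tight, then all paths with gap at most $cx$ stay in that slab.
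\end{proof}

Let $\varphi$ be a mode supported in $I$, with values in the span of $e_1,\ldots,e_m$. Let $T^j_\varphi$ apply the shear to the Poisson points of $\Sigma_j$ only. This map preserves $\PP$ and does not change the second maximum in $U_j$. It acts by (\ref{shear}) on the paths in the first maximum. Its first consequence is that a small gap is unlikely unless the geodesic is straight.

\begin{lemma}\label{wegner}
Fix $\eta\in(0,1/10)$. Let $\psi$ be a scalar mode of norm one supported in $I$, which is a deterministic function of $k-t$. Suppose that $\xi=\langle X^i,\psi\rangle$, with $i\leq m$, has $\bE\xi^4=O(\Theta)$. Then
\[
\wt\big(|\xi|\geq\sqrt x,\ \eta x\text{ is spread}\big)\leq(C\eta+o(1))\Theta .
\]
\end{lemma}

\begin{proof}
By symmetry, consider $\xi\geq\sqrt x$. By Lemma~\ref{slab}, outside a negligible family one of the events
\[
E_j=\{0<U_j\leq\eta x,\ \langle Y^i_j,\psi\rangle\geq\sqrt x\}
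\]
occurs. Write $T_\theta=T^j_{\theta e_i\psi}$. On $E_j$ we have $U_j\circ T_\theta\geq\theta\sqrt x/2$ for $0\leq\theta\leq\sqrt x$. Let $\theta$ run through $[\sqrt x/2,\sqrt x]$ in steps of $3\eta\sqrt x$. The sets $T_\theta E_j$ are then disjoint and contained in $\{U_j\geq x/4\}$. Hence $\sum_j\bP(E_j)\leq6\eta\,\bP(U\geq x/4)$. Finally $\wt(U\geq x/4)\leq C\Theta$, by Lemma~\ref{slab} with $c=1/8$.
\end{proof}

\begin{lemma}\label{nondeg}
We have $\liminf h(\tau)/\Theta>0$.
\end{lemma}

\begin{proof}
Otherwise $h(K\tau)=o(\Theta)$ along a subsequence. Then for every fixed $\eta$ the level $\eta x$ is spread outside a negligible family. Also $a(\sigma)=(1+o(1))\Theta$ for some $\sigma\leq\tau$. Write
\[
\frac{X^1(t+\sigma)-X^1(t)}{\sqrt\sigma}=\frac{\xi_++\xi_-}{\sqrt2},\qquad
\xi_+=\frac{X^1(t+2\sigma)-X^1(t)}{\sqrt{2\sigma}} .
\]
Here $\xi_-=\langle X^1,\psi\rangle$, where $\psi$ is the tent function of norm one on $[t,t+2\sigma]$. Lemma~\ref{wegner} with $\eta\downarrow0$ gives $\bE\xi_-^4=o(\Theta)$. But then $a(\sigma)\leq a(2\sigma)/4+o(\Theta)$, which contradicts (\ref{flat2}).
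\end{proof}

We pass to a subsequence along which $h(\tau)/\Theta\to c_*>0$.

\subsection{The transport equation}
A \emph{test function} is a left-continuous step function $f$ with compact support and dyadic rational breakpoints. Put
\[
V(f)=\tau^{-1/2}\sum_kf\Big(\frac{k-t}\tau\Big)\nabla X(k)\in\R^d,\qquad Z(f)=\int f\,dW\in\R^m,
\]
where $W$ is now two-sided. For test functions $f_1,\ldots,f_q$, let $\xi=(V^i(f_l))_{i\leq m,\,l\leq q}$ and $Z=(Z^i(f_l))_{i\leq m,\,l\leq q}$. These are vectors of $\R^p$, with $p=mq$.

\begin{proposition}\label{limit}
Let $F$ be bounded and continuous on $[0,\infty]\times\R^p$, and zero near $(0,0)$. Then
\[
\frac1\Theta\int_0^\infty\bE F\Big(\frac{G_x}x,\frac\xi{\sqrt x}\Big)\,x\,dx\ \longrightarrow\
c_*\int_0^\infty\E F\Big(\frac{\mathcal E}x,\frac Z{\sqrt x}\Big)\,x\,dx .
\]
\end{proposition}

\begin{proof}
We first assume that the $f_l$ are orthonormal and have integral zero. Choose $M$ and the nodes so as to include all their breakpoints. Then $\xi=\xi(X)$, where $\xi(\gamma)=(\langle\gamma,\varphi_\alpha\rangle)_{\alpha\leq p}$ for orthonormal modes $\varphi_\alpha$ supported in $I$. This vector depends only on the positions of $\gamma$ at the nodes, and $\bE|\xi|^4=O(\Theta)$.

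Denote the left side by $\mu_d(F)$. We have $\wt(G_x>cx)=c^{-2}h(\tau/c)$. So the measures $\mu_d$ on $(0,\infty)\times\R^p$, with coordinates $(g,y)$, have bounded mass on each set $\{g>c\}$. Let $\mu$ be a vague subsequential limit.

\emph{Step 1: two other descriptions of $\mu$.}
Let $F$ be continuous with compact support in $(0,\infty)\times\R^p$. Take $\eta$ small with $1/\eta$ an integer. Apply Lemmas~\ref{dich} and~\ref{slab} and (\ref{Gx}) at the levels $\eta x,2\eta x,\ldots,x/\eta$. If $\eta x$ is spread, then $G_x$ and $U$ are at most $\eta x$. Otherwise we may assume that $X$ is centered. Then $Y=X$, and either $|G_x-U|\leq\eta x$ or both exceed $x/\eta$. Letting $\eta\downarrow0$ after the limit, we obtain
\begin{equation}\label{muU}
\mu(F)=\lim\frac1\Theta\int_0^\infty\sum_j\bE F\Big(\frac{U_j}x,\frac{\xi(Y_j)}{\sqrt x}\Big)\,x\,dx .
\end{equation}
The same argument allows us to replace $G_x$ by $G_{\beta x}$, for fixed $\beta>0$. A change of variable in $x$ then gives
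\begin{equation}\label{homog}
\int F(\beta g,\sqrt\beta\,y)\,d\mu=\beta^2\mu(F).
\end{equation}

\emph{Step 2: invariance.}
For $\theta\in\R^p$ let
\[
A_\theta(g,y)=\big(g+\theta\cdot y-\tfrac12|\theta|^2,\ y-\theta\big).
\]
Let $F\geq0$ be smooth with compact support in $(0,\infty)\times\R^p$. We claim that for small $\theta$,
\begin{equation}\label{inv}
\mu(F\circ A_\theta)\leq\mu(F)+C_F|\theta|^4 .
\end{equation}
Fix $\eta>0$ such that $F\circ A_\theta$ is supported in $\{g>\eta\}$ for all small $\theta$. By Lemmas~\ref{dich} and~\ref{slab}, in computing $\mu(F\circ A_\theta)$ from (\ref{muU}) we may assume that $\eta x$ is tight and that $Y_j=X$ for the slab with $U_j>0$. We also discard the events $B(2^l\eta x,R)$ for $l\geq1$, with $R=c/|\theta|$. By Lemma~\ref{regular}, their total weight is at most $C_F|\theta|^4\Theta$.

Let $\varphi=\sqrt x\sum_\alpha\theta_\alpha\varphi_\alpha$. A path with gap in $(2^{l-1}\eta x,2^l\eta x]$ now satisfies
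\[
|\langle\gamma-X,\varphi\rangle|\leq C|\theta|R\sqrt{2^l\eta}\,x<\gap(\gamma),
\]
provided that $c$ is small in terms of $\eta$. Such a path does not overtake $X$ under the shear. So the maximizer within $\Sigma_j$ after $T^j_\varphi$ comes from a path with gap at most $\eta x$. As this level is tight, that path has $|\xi(\gamma)-\xi(X)|\leq C\sqrt{x/K}$. By (\ref{shear}),
\[
\Big(\frac{U_j}x,\frac{\xi(Y_j)}{\sqrt x}\Big)\circ T^j_\varphi=A_\theta\Big(\frac{U_j}x,\frac{\xi(Y_j)}{\sqrt x}\Big)+O(K^{-1/2}).
\]
On the other hand, the $j$th term of (\ref{muU}) is unchanged by composition with $T^j_\varphi$. Since $F\geq0$, restricting it to the events just described can only decrease it. This proves (\ref{inv}).

\emph{Step 3: solution.}
Expanding (\ref{inv}) to first order at $\theta$ and at $-\theta$ gives
\[
\int(y\,\partial_gF-\nabla_yF)\,d\mu=0 .
\]
By linearity this holds for all smooth compactly supported $F$. In the coordinates $v=g+|y|^2/2$ and $y$, it says that $\nabla_y\mu=0$ on $\{|y|^2<2v\}$. The sections of this domain are balls, so $\mu=\varrho(dv)\,dy$ there for some measure $\varrho$. By (\ref{homog}), $\varrho$ is a multiple of $v^{-3-p/2}dv$. Thus $\mu$ is a multiple of
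\[
(g+|y|^2/2)^{-3-p/2}\,dg\,dy .
\]
The measure on the right side of the proposition has the same form, since its density is proportional to $\int_0^\infty x^{2+p/2}e^{-x(g+|y|^2/2)}dx$.

No mass escapes. Indeed, for $L\geq1$ we have $\mu_d(g>L)\leq L^{-2}$ and $\mu_d(|y|>L)\leq CL^{-4}$. Also $\limsup\mu_d(g\leq\eta,|y|\geq\delta)\leq C_\delta\eta$, by Lemmas~\ref{dich} and~\ref{wegner} after rescaling $x$. Finally $\mu_d(g>1)=h(\tau)/\Theta\to c_*$ and $\int_0^\infty\PP(\mathcal E>x)\,x\,dx=1$. This identifies the multiple.

\emph{Step 4: general test functions.}
A linear change of variables covers all families with integral zero. For a general $f$, subtract $(\int f)L^{-1}\one_{(0,L]}$, with $L$ a large power of two. By (\ref{flat2}), the resulting error in $V^i(f)$ has fourth moment at most $C_fL^{-2}\Theta$ in the limit. Hence the family where this error exceeds $\delta\sqrt x$ has weight at most $C_f\delta^{-4}L^{-2}\Theta$. Let $L\to\infty$.
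\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Let $P$ be a homogeneous polynomial of degree four. The function $F(y)=2P(y)|y|^{-4}\one_{|y|>1}$ is bounded, and continuous almost everywhere for the limit measure. So Proposition~\ref{limit} applies to it and gives
\begin{equation}\label{quartic}
\bE P(\xi)/\Theta\to c_*\,\E P(Z).
\end{equation}

\emph{Part (a).}
For a test function with $\int f^2=1$, put $D_f=|V(f)|^2/d$. Thus $D=D_{\one_{(0,1]}}$. For a uniformly random orthonormal pair $u_1,u_2$ in $\R^d$,
\[
\E(u_1\cdot v)^2(u_2\cdot v')^2=\frac{(d+1)|v|^2|v'|^2-2(v\cdot v')^2}{d(d-1)(d+2)} .
\]
By isotropy, therefore, $\bE[V^1(f)^2V^2(f')^2]=(1+O(1/d))\,\bE[D_fD_{f'}]$. So (\ref{quartic}) gives $\bE[D_fD_{f'}]/\Theta\to c_*$ for all such $f,f'$. Consequently
\begin{equation}\label{helix}
\bE D^2/\Theta\to c_*,\qquad\bE(D_f-D)^2=o(\Theta).
\end{equation}
Taking normalized indicators for $f$ proves (a) with $s,s'$ restricted to any fixed dyadic grid.

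By (\ref{flat2}), an increment of $X$ over a time $\sigma\leq\tau$, with $\sigma$ a power of two, has fourth moment at most $Cd^2\sigma^2\Theta$. Dyadic chaining gives
\begin{equation}\label{modulus}
\bE\sup_{|s-s'|\leq\delta}\frac{|X(t+s\tau)-X(t+s'\tau)|^4}{d^2\tau^2}\leq C\delta\,\Theta ,
\end{equation}
with $s,s'\in[0,1]$. This extends (a) to all $s,s'$.

\emph{Part (b).}
The bound (\ref{modulus}) also holds for a single coordinate, without the factor $d^2$. For any random variable $\zeta$ we have $\widehat\bP(|\zeta|>\eta\sqrt D)\leq\eta^{-4}\bE\zeta^4/\bE D^2$. So the rescaled paths are tight under $\widehat\bP$, and it remains to find the finite dimensional limits.

Let $\xi$ list the first $m$ coordinates of finitely many $V(\one_{(0,s]})$ with $s$ dyadic, and let $Z$ list the corresponding values of $W$. Let $H$ be continuous with compact support in $\R^p\times[0,\infty]^2$. Denote the two gaps in (b) by $G$ and $G'$. Choose a continuous $\chi\geq0$ with compact support in $(0,\infty)$ and $\int_0^\infty\chi(1/x)\,x\,dx=1$. Then
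\begin{equation}\label{final}
\bE\Big[D^2H\Big(\frac\xi{\sqrt D},\frac GD,\frac{G'}D\Big)\Big]
=\int_0^\infty\bE\Big[\chi\Big(\frac Dx\Big)H\Big(\frac\xi{\sqrt D},\frac GD,\frac{G'}D\Big)\Big]\,x\,dx .
\end{equation}
The integrand lives on a family of weight $O(\Theta)$, on which $D/x$ stays in a compact set. Apply Lemma~\ref{dich} and the remark after (\ref{Gx}) on a fine grid of levels. This shows that replacing both $G$ and $G'$ by $G_x$ costs $o(\Theta)$.

Next let $q$ be a power of two, and put
\[
f_l=\sqrt q\,\one_{((l-1)/q,\,l/q]},\qquad D^{(q)}=\frac1q\sum_{l=1}^qV^1(f_l)^2,\qquad z_q=\frac1q\sum_{l=1}^qZ^1(f_l)^2 .
\]
By isotropy, $\bE[V^1(f_l)^2D]=\bE[D_{f_l}D]$. So (\ref{quartic}) and (\ref{helix}) give
\[
\bE(D^{(q)}-D)^2/\Theta\to2c_*/q .
\]
Since $\wt(|D^{(q)}-D|>\delta x)=\bE(D^{(q)}-D)^2/(2\delta^2)$, we may replace $D$ by $D^{(q)}$ on the right of (\ref{final}). The upper limit of the error, divided by $\Theta$, tends to zero as $q\to\infty$.

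After these replacements Proposition~\ref{limit} applies. The right side of (\ref{final}), divided by $\Theta$, then tends to
\[
c_*\,\E\Big[z_q^2\,H\Big(\frac Z{\sqrt{z_q}},\frac{\mathcal E}{z_q},\frac{\mathcal E}{z_q}\Big)\Big].
\]
As $q\to\infty$ we have $z_q\to1$ in $L^2$, so this tends to $c_*\E H(Z,\mathcal E,\mathcal E)$. Dividing by $\bE D^2/\Theta\to c_*$, we obtain the convergence in (b).

Thus (a) and (b) eventually hold along our subsequence of bad scales. This contradiction proves the theorem.\qed

\end{document}
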